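\documentclass[11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\Roman*),nosep}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\one}{\mathbf{1}}

\title{\bfseries Polynomial Erd\H{o}s discrepancy and the\\ multiplicative structure of syndetic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

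\begin{document}
\maketitle

\begin{abstract}
Tao's solution of the Erd\H{o}s discrepancy problem shows that every sequence of unit vectors in a Hilbert space has unbounded sums along the progressions $d,2d,\dots,nd$. We determine the polynomials $Q$ for which this remains true when the step $d$ is required to be a value of $Q$. For sequences of unit vectors, the condition is that $Q$ have a root modulo every positive integer. For sequences of signs, the condition is that $Q$ have a root modulo every power of $2$. In particular, square steps suffice. The argument uses nothing about multiplicative functions or the distribution of the primes, so it also gives a new proof of Tao's theorem. By the same method, we show that every set of natural numbers with bounded gaps contains multiplicative cubes of every dimension generated by $k$-th powers. Both results come from combining a polynomial version of arithmetic Kakeya sets with the Chinese remainder theorem.
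\end{abstract}

\tableofcontents

\section{Introduction}

Let $f$ be a function from $\N=\{1,2,\dots\}$ to a Hilbert space, and let $Q\in\Z[u]$ be non-constant with positive leading coefficient. The \emph{discrepancy of $f$ along $Q$} is
\[
\disc_Q(f)=\sup\Big\{\big\|f(d)+f(2d)+\dots+f(nd)\big\| \ \Big|\ n\in\N,\ d\in Q(\N)\cap\N\Big\}.
\]
This paper has three aims: 1) to characterize the polynomials along which every sequence of signs, or of unit vectors, has infinite discrepancy; 2) to find multiplicative configurations that occur in all sets with bounded gaps; and 3) to prove the principle behind both, which says that in a finite coloring of the integers, some polynomial pattern recurs in several prescribed residue classes.

\subsection{Discrepancy along polynomial steps}

Erd\H{o}s \cite{Erd} asked whether every sequence of signs has unbounded sums along the \emph{homogeneous} progressions $d,2d,\dots,nd$. For arbitrary arithmetic progressions this follows from van der Waerden's theorem or from the mean square argument of Roth \cite{Roth}. The difficulty is that a homogeneous progression lies in a single, predetermined residue class modulo its step. Tao answered the question in 2015.

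\begin{theorem}[{\cite[Thm.~1.1]{TaoEDP}}]\label{thm:tao}
Let $Q(u)=u$. Every sequence $f$ of unit vectors in a real or complex Hilbert space satisfies $\disc_Q(f)=\infty$.
\end{theorem}

Tao's proof begins with a reduction, due to the Polymath5 project (see \cite{Gow}), to completely multiplicative functions. It continues with a logarithmically averaged form of the two-point Elliott conjecture \cite{TaoEll}, which rests on the work of Matom\"aki and Radziwi\l\l{} \cite{MR}. Later work has treated weighted sums \cite{Fra} and function fields \cite{KMT}, and finite sets of steps were considered in \cite{HP}.

The reduction to multiplicative functions averages over steps $d$ in multiplicative F\o lner sets. The squares have density zero along such sets, so the reduction is not available for square steps. Our first main result settles the problem for every polynomial.

\begin{maintheorem}\label{thm:A}
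Let $Q\in\Z[u]$ be non-constant with positive leading coefficient.
\begin{enumerate}
\item Every sequence $f$ of unit vectors in every real or complex Hilbert space satisfies $\disc_Q(f)=\infty$ if and only if $Q$ has a root modulo every positive integer.
\item Every sequence $f:\N\to\{-1,1\}$ satisfies $\disc_Q(f)=\infty$ if and only if $Q$ has a root modulo every power of $2$.
\end{enumerate}
\end{maintheorem}

The polynomials in (I) are called \emph{intersective}. By a theorem of Kamae and Mend\`es France \cite{KMF}, they are also the polynomials for which the Furstenberg--S\'ark\"ozy theorem holds. Examples are $u^k$, $u^2-1$, and $(u^3-19)(u^2+u+1)$. The condition in (II) is much weaker. Every sequence of signs has infinite discrepancy along $3u+1$ and along $u^2+7$, although the sequence $e^{2\pi i n/3}$ has finite discrepancy along both. Some sequence of signs has finite discrepancy along $u^2+1$.

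The case $Q(u)=u$ of (I) is Theorem~\ref{thm:tao}, which we do not use. The proof of Theorem~\ref{thm:A} needs only the Chinese remainder theorem, Hensel's lemma, and textbook probability and harmonic analysis.

Theorem~\ref{thm:tao} implies that a completely multiplicative sequence of signs has unbounded partial sums. Taking $Q(u)=u^k$ shows that far less than multiplicativity is needed.

\begin{corollary}
Let $k\in\N$. If $f:\N\to\{-1,1\}$ satisfies $f(nd^k)=f(n)$ for all $n,d\in\N$, then the partial sums of $f$ are unbounded. In particular, this holds whenever $f(n)$ depends only on the squarefree part of $n$.
\end{corollary}

\subsection{Multiplicative configurations in syndetic sets}

A subset of $\N$ or of $\Z$ is \emph{syndetic} if, for some $K$, it meets every interval of length $K$ in $\N$ or in $\Z$, respectively. Beiglb\"ock, Bergelson, Hindman, and Strauss \cite{BBHS} asked whether every syndetic subset of $\N$ contains arbitrarily long geometric progressions. Glasscock, Koutsogiannis, and Richter \cite{GKR} proved this for typical return-time sets $R(x,U)=\{n\in\N\mid T^nx\in U\}$ in minimal topological dynamical systems. Glasscock then obtained the following stronger result, which was the starting point for the present work. Write $\N_{N,1}$ for the multiplicative semigroup of natural numbers congruent to $1$ modulo $N$.

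\begin{theorem}[{cf.\ \cite[Thm.~B]{Gla}}]\label{thm:glasscock}
Let $(X,T)$ be a minimal system. For a residual set of $x\in X$ and every non-empty, open $U\subseteq X$, there is $N\in\N$ such that $R(x,U)$ contains a dilate of each finite subset of $\N_{N,1}$.
\end{theorem}

Much less is known about arbitrary syndetic sets. Both \cite{GKR} and \cite{Gla} record as open the question of whether such a set must contain two distinct elements whose ratio is the square of an integer. Patil \cite{Pat} proved this for sets with gaps at most $2$. Density alone cannot decide such questions, as the squarefree numbers show. Our second main result treats all powers, and cubes of all dimensions.

\begin{maintheorem}\label{thm:B}
Let $A\subseteq\N$ be syndetic and finitely colored. For all $k,\ell,N\in\N$, there exist $n\in\N$ and pairwise coprime $a_1,\dots,a_\ell\in\N_{N,1}\setminus\{1\}$ such that the $2^\ell$ numbers
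\[
n\prod_{i\in I}a_i^k,\qquad I\subseteq\{1,\dots,\ell\},
\]
all belong to $A$ and have the same color.
\end{maintheorem}

Thus, for these configurations, the residual set in Theorem~\ref{thm:glasscock} can be replaced by all of $X$. We do not settle the question about geometric progressions; see Section~\ref{sec:open}.

\subsection{Patterns in prescribed residue classes}

Finite discrepancy and syndeticity are both hypotheses that hold everywhere in $\N$, and not only on average. We are therefore free to inspect the integers at very atypical places. The following theorem makes use of that freedom. A polynomial $V\in\Z[u]$ has \emph{no fixed prime divisor} if no prime divides all of its values.

\begin{maintheorem}\label{thm:C}
Let $\PP\subseteq\Z[u]$ be finite, let $V\in\Z[u]$ have no fixed prime divisor, and let $r\in\N$. There exist $L\in\N$ and a finite set $Y\subseteq\N$ with the following property. For every $r$-coloring $\chi$ of $\Z$ and every interval $I$ of length $L$, there are $y\in Y$ and integers $n_P\in I$, $P\in\PP$, such that
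\begin{enumerate}
\item $V(y)$ divides $n_P+P(y)$ for every $P\in\PP$; and
\item the pattern $\big(\chi(n_P+P'(y))\big)_{P'\in\PP}$ is the same for every $P\in\PP$.
\end{enumerate}
\end{maintheorem}

In words, there is one colored pattern, any one of whose points can be made divisible by $V(y)$. A property of all homogeneous progressions with step $V(y)$ then holds for every progression with that step inside the pattern. Up to the effect of small primes, this removes homogeneity from the discrepancy problem.

Two earlier ideas are combined in the proof. The first comes from Tao's entropy decrement argument \cite{TaoEll}: the colors seen near $n$ cannot carry much information about the residues of $n$ to many coprime moduli. The second is due to Ruzsa \cite{Ruz} and Green and Ruzsa \cite[Sec.~4]{GR}, who used the Chinese remainder theorem to turn a small set containing many progressions (an \emph{arithmetic Kakeya set}) into a small set containing many multiples of primes. We construct polynomial Kakeya sets and read the colors on them rather than on an interval. There are then far more moduli than points, and the pigeonhole principle takes the place of the entropy decrement.

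\subsection{Organization of the paper}

Section~\ref{sec:kakeya} constructs the Kakeya sets. Section~\ref{sec:patterns} proves Theorem~\ref{thm:C} and a version of it for unit vectors. Theorem~\ref{thm:A} is proved in Section~\ref{sec:disc} and Theorem~\ref{thm:B} in Section~\ref{sec:syndetic}; these two sections are independent of each other. Section~\ref{sec:open} lists some questions.

\section{Polynomial Kakeya sets}\label{sec:kakeya}

We write $[L]=\{1,\dots,L\}$ and $e(\beta)=e^{2\pi i\beta}$. The symbol $\E$ denotes an average over a finite set, and $v_p$ is the $p$-adic valuation. The length of an interval of integers is its cardinality. The zero polynomial has degree $-\infty$.

\subsection{Small unions of polynomial configurations}

We first translate many copies of a polynomial configuration so that their union is much smaller than the number of copies. The proof lowers the degree by taking differences, in the manner of Bergelson's PET induction \cite{Ber}.

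\begin{lemma}\label{lem:kakeya}
For all $D\geq0$, $s\in\N$, and $\eps>0$, there is $N(D,s,\eps)\in\N$ with the following property. Let $P_1,\dots,P_s\in\Z[u]$, not necessarily distinct, have degree at most $D$, and let $M\in\N$. There are a set $T\subseteq M\Z$ with $1\leq|T|\leq N(D,s,\eps)$ and polynomials $B_t\in M\Z[u]$, $t\in T$, of degree less than $D$ such that
\begin{equation}\label{eq:slice}
\big|\{B_t(u)+P_i(u+t)\mid t\in T\}\big|\leq\eps|T|
\end{equation}
for every $i\in[s]$.
\end{lemma}

\begin{proof}
We use induction on $D$. If $D=0$, take $B_t=0$ and any $T\subseteq M\Z$ of size $\lceil1/\eps\rceil$.

Let $D\geq1$. For $j=0,\dots,s$ in turn, we construct $T$ and $(B_t)$ of the required form for which \eqref{eq:slice} holds for all $i\leq j$ and $|T|\leq N_j$, where $N_j$ depends only on $D$, $j$, and $\eps$. For $j=0$, take $T=\{0\}$, $B_0=0$, and $N_0=1$.

Suppose that $T$ and $(B_t)$ have been constructed for $j-1$. The polynomials
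\[
P'_t(u)=B_t(u)+P_j(u+t)-P_j(u),\qquad t\in T,
\]
have degree at most $D-1$. Let $M'$ be a multiple of $M$ that exceeds the diameter of $T$. The induction hypothesis gives a non-empty $T'\subseteq M'\Z$ with $|T'|\leq N(D-1,N_{j-1},\eps)$ and polynomials $B'_{t'}\in M'\Z[u]$ of degree less than $D-1$ such that
\begin{equation}\label{eq:slice2}
\big|\{B'_{t'}(u)+P'_t(u+t')\mid t'\in T'\}\big|\leq\eps|T'|\qquad\text{for each }t\in T.
\end{equation}
The sums $t+t'$ are distinct, so $T+T'\subseteq M\Z$ has $|T||T'|$ elements. Define
\[
B''_{t+t'}(u)=B_t(u+t')+B'_{t'}(u)+P_j(u)-P_j(u+t').
\]
This polynomial lies in $M\Z[u]$ and has degree less than $D$. For every $i$,
\[
B''_{t+t'}(u)+P_i(u+t+t')=\big[B_t(u+t')+P_i(u+t'+t)\big]+B'_{t'}(u)+P_j(u)-P_j(u+t').
\]
If $i<j$ and $t'$ is fixed, the bracket takes at most $\eps|T|$ values as $t$ varies. If $i=j$, the right-hand side equals $P_j(u)+B'_{t'}(u)+P'_t(u+t')$, which for fixed $t$ takes at most $\eps|T'|$ values by \eqref{eq:slice2}. In both cases there are at most $\eps|T||T'|$ values in total. So $T+T'$ and $(B''_{t+t'})$ complete step $j$, with $N_j=N_{j-1}N(D-1,N_{j-1},\eps)$.
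\end{proof}

\subsection{Pairwise coprime moduli}

The bound on $|T|$ in Lemma~\ref{lem:kakeya} does not depend on $M$. This lets us attach pairwise coprime moduli to the copies.

\begin{lemma}\label{lem:integer}
Let $\PP\subseteq\Z[u]$ be finite and non-empty, let $V\in\Z[u]$ have no fixed prime divisor, let $m,y_0\in\N$, and let $\eps>0$. There are a finite, non-empty set $T$ and integers $y_t\geq y_0$ and $b_t\in m\Z$, $t\in T$, such that
\begin{enumerate}
\item the integers $V(y_t)$ are non-zero, pairwise coprime, and coprime to $m$; and
\item the set $R=\{b_t+P(y_t)\mid t\in T,\ P\in\PP\}$ has at most $\eps|T|$ elements.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s=|\PP|$, let $D\geq0$ bound the degrees in $\PP$, and put $N=N(D,s,\eps/s)$. Choose $M$ to be divisible by $2m$ and by every prime up to $N\deg V$, and to exceed the distance between any two complex roots of $V$. Let $T\subseteq M\Z$ and $(B_t)$ be given by Lemma~\ref{lem:kakeya} with $\eps/s$ in place of $\eps$.

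For distinct $t,t'\in T$, the polynomials $V(u+t)$ and $V(u+t')$ have no common root. The ideal that they generate in $\Z[u]$ therefore contains a non-zero integer $c_{t,t'}$.

For every prime $p$, there is a residue $w$ modulo $p$ such that $p\nmid V(w+t)$ for all $t\in T$. Indeed, if $p\mid M$, then any $w$ with $p\nmid V(w)$ will do. If $p\nmid M$, then at most $N\deg V<p$ residues are excluded, because $V$ is non-zero modulo $p$. Choose a large integer $w$ that has this property for all primes dividing $M\prod_{t\neq t'}c_{t,t'}$, and put $y_t=w+t$ and $b_t=B_t(w)$.

Each $V(y_t)$ is coprime to $2m$, and so is non-zero. A common prime factor of $V(y_t)$ and $V(y_{t'})$ would divide $c_{t,t'}$, which is impossible. This proves (I), and (II) follows by evaluating \eqref{eq:slice} at $u=w$.
\end{proof}

\section{Patterns in prescribed residue classes}\label{sec:patterns}

In both proofs in this section we may enlarge $\PP$, so we assume that $s=|\PP|\geq2$. Put $\kappa=s/(s-1)$.

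\begin{lemma}\label{lem:pigeon}
Let $T$ be a finite set, and let $\varphi$ be a function on $\PP^T$ that takes fewer than $\kappa^{|T|}$ values. There are $t\in T$ and a fiber of $\varphi$ on which the coordinate $\alpha\mapsto\alpha_t$ takes every value in $\PP$.
\end{lemma}

\begin{proof}
Some fiber has more than $(s-1)^{|T|}$ elements. It is contained in the product of its coordinate projections, so one of these has $s$ elements.
\end{proof}

\subsection{Finite colorings: proof of Theorem \ref{thm:C}}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Choose $\eps>0$ with $r^\eps<\kappa$, and apply Lemma~\ref{lem:integer} with $m=y_0=1$. Put $Y=\{y_t\mid t\in T\}$ and $L=\prod_t|V(y_t)|+2\max_t|b_t|$.

Let $\chi$ and $I$ be given. For each $\alpha\in\PP^T$, the Chinese remainder theorem gives an integer $n(\alpha)$ such that $n(\alpha)+b_t\in I$ and
\begin{equation}\label{eq:crt}
V(y_t)\ \big|\ n(\alpha)+b_t+\alpha_t(y_t)\qquad\text{for all }t\in T.
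\end{equation}
Let $\varphi(\alpha)$ be the coloring $z\mapsto\chi(n(\alpha)+z)$ of $R$. The function $\varphi$ takes at most $r^{|R|}<\kappa^{|T|}$ values. By Lemma~\ref{lem:pigeon}, there are $t\in T$ and elements $\alpha^P$, $P\in\PP$, of a single fiber with $\alpha^P_t=P$. Take $y=y_t$ and $n_P=n(\alpha^P)+b_t$. Then (I) follows from \eqref{eq:crt}. Statement (II) holds because $b_t+P'(y_t)\in R$ for all $P'\in\PP$.
\end{proof}

\subsection{Sequences of unit vectors}

For unit vectors, the Gram matrix plays the role of the pattern. We reduce to finitely many colors by random hyperplane rounding, as in \cite{GW}.

\begin{theorem}\label{thm:vector}
Let $\PP\subseteq\Z[u]$ be finite, let $V\in\Z[u]$ have no fixed prime divisor, let $m,y_0\in\N$, and let $\delta>0$. Let $f$ be a sequence of unit vectors in a real Hilbert space. There are an integer $y\geq y_0$ with $V(y)$ coprime to $m$ and integers $n_P\in m\Z$, $P\in\PP$, such that
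\begin{enumerate}
\item for all $P,P'\in\PP$, we have $n_P+P'(y)>0$ and $V(y)\mid n_P+P(y)$; and
\item any two of the matrices
\[
\Big(\big\langle f(n_P+P'(y)),\,f(n_P+P''(y))\big\rangle\Big)_{P',P''\in\PP},\qquad P\in\PP,
\]
differ by at most $\delta$ in each entry.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $\eta\in(0,1)$, then $k\in\N$, and then $\eps>0$ so that
\[
(3s/\eta)^\eta<\sqrt\kappa,\qquad \frac{s^2\pi^2}{k\delta^2}\leq\eta,\qquad 2^{k\eps}<\sqrt\kappa.
\]
Apply Lemma~\ref{lem:integer}. For each $\alpha\in\PP^T$, choose $n(\alpha)\in m\Z$ that satisfies \eqref{eq:crt} and is so large that $n(\alpha)+R\subseteq\N$.

Fix $\alpha$. Let $g_1,\dots,g_k$ be independent standard Gaussian vectors in the span of $f(n(\alpha)+R)$. Color $z\in R$ by the $k$ signs of the inner products $\langle f(n(\alpha)+z),g_i\rangle$. Two unit vectors at angle $\vartheta$ receive different signs from $g_i$ with probability $\vartheta/\pi$. We therefore estimate the angle between $f(n(\alpha)+z)$ and $f(n(\alpha)+z')$ by $\pi/k$ times the number of places in which the colors of $z$ and $z'$ differ. This estimate has the correct mean and variance at most $\pi^2/(4k)$. Its error exceeds $\delta/2$ with probability at most $\pi^2/(k\delta^2)$.

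Call $t$ \emph{exceptional} if the error exceeds $\delta/2$ for some pair of points in $\{b_t+P(y_t)\mid P\in\PP\}$. The expected number of exceptional $t$ is at most $\eta|T|$. Fix an outcome $\chi_\alpha$ of the coloring whose exceptional set $E_\alpha$ has at most this size, and define
\[
\varphi(\alpha)=\big(\chi_\alpha,\ E_\alpha,\ \alpha|_{E_\alpha}\big).
\]
The number of values of $\varphi$ is at most
\[
2^{k|R|}\sum_{j\leq\eta|T|}\binom{|T|}{j}s^j
\leq2^{k\eps|T|}(s/\eta)^{\eta|T|}(1+\eta)^{|T|}<\kappa^{|T|}.
\]
By Lemma~\ref{lem:pigeon}, there are $t\in T$ and elements $\alpha^P$ of a single fiber with $\alpha^P_t=P$. These elements have a common exceptional set and agree on it, so $t$ does not belong to it. Take $y=y_t$ and $n_P=n(\alpha^P)+b_t$. Then (I) holds. The elements $\alpha^P$ have the same coloring, so corresponding angles are within $\delta/2$ of a common estimate. Since the cosine is $1$-Lipschitz, (II) follows.
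\end{proof}

\section{Discrepancy along polynomial steps}\label{sec:disc}

In this section, $Q\in\Z[u]$ has degree $D\geq1$ and leading coefficient $a>0$. A complex Hilbert space is also a real one with the same norm, so it suffices to treat real spaces. In Sections~\ref{sec:model}--\ref{sec:remove}, we assume that $f$ is a sequence of unit vectors in a real Hilbert space with
\[
\disc_Q(f)\leq C<\infty.
\]
We first transfer $f$ to a function on a larger ring, where it has bounded sums along many more progressions. We then show that this function has rational spectrum. Finally, by passing to subgroups, we remove from the denominators of the spectrum the primes $p$ for which $Q$ has a root in $\Z_p$.

\subsection{Transference to a ring of polynomials}\label{sec:model}

Let $\Zh=\prod_p\Z_p$ be the ring of profinite integers. Take an indeterminate $u_\tau$ for each $\tau\in\Zh$. Let $x\mapsto\hat x$ be the homomorphism of $\Q$-algebras from $\Q[u_\tau:\tau\in\Zh]$ to $\Zh\otimes\Q$ that sends $u_\tau$ to $\tau$, and define
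\[
\Gamma=\big\{x\in\Q[u_\tau:\tau\in\Zh]\ \big|\ \hat x\in\Zh\big\}.
\]
Rings of this kind are familiar from models of weak arithmetic; see \cite{MM}. The map $\Gamma\to\Zh$ is onto. For $d\in\N$, we have $x\in d\Gamma$ if and only if $\hat x\in d\Zh$, so $d\Gamma$ has index $d$ in $\Gamma$.

Call a polynomial \emph{positive} if it is non-constant and its homogeneous part of top degree has non-negative coefficients. Positivity is preserved by sums, products, multiplication by positive rationals, and addition of constants. If $y$ is positive, then so is $Q(y)$. Every $x\in\Gamma$ is a difference of two positive elements of $\Gamma$, namely $x+u_0^n$ and $u_0^n$ for large $n$.

We say that $y\in\Gamma$ has \emph{level} $d\in\N$ if $y$ is positive and $Q(\hat y)\in d\,\Zh^\times$. One should think of $Q(y)$ as $d$ times an integer with no small prime factors. The next lemma makes this precise.

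\begin{lemma}\label{lem:specialize}
Let $X\subseteq\Gamma$ be finite, and let $V\in X$ be positive with $\hat V\in\Zh^\times$. There is a homomorphism of $\Q$-algebras $x\mapsto x^*$ from $\Q[u_\tau:\tau\in\Zh]$ to $\Q[u]$ that preserves positivity, maps $X$ into $\Z[u]$, and maps $V$ to a polynomial with no fixed prime divisor.
\end{lemma}

\begin{proof}
Choose $q\in\N$ such that $qx$ has integer coefficients for all $x\in X$. Let $c\in\N$ be the sum of the top degree coefficients of $qV$, and put $M=q^2c\,(\deg V)!$. Choose integers $a_\tau\equiv\tau\pmod M$, and set $u_\tau^*=a_\tau+Mu$. This substitution preserves positivity.

For $x\in X$, the non-constant coefficients of $qx^*$ are multiples of $M$, and its constant term is an integer congruent to $q\hat x$ modulo $M$. Hence $x^*\in\Z[u]$ and $x^*(0)\equiv\hat x\pmod{M/q}$. A prime that divides $M$ also divides $M/q$, so it does not divide $V^*(0)$. Any other prime exceeds $\deg V$ and does not divide the leading coefficient $cM^{\deg V}/q$ of $V^*$. It therefore cannot divide every value of $V^*$.
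\end{proof}

In the following theorem, the starting point $x$ has to be divisible only by the level $d$, and not by the step $Q(y)$.

\begin{theorem}\label{thm:model}
There is a function $F$ from $\Gamma$ to the unit sphere of a real Hilbert space such that
\begin{equation}\label{eq:model}
\Big\|\sum_{j=0}^{K-1}F\big(x+jQ(y)\big)\Big\|\leq2C
\end{equation}
for all $K,d\in\N$, all $y\in\Gamma$ of level $d$, and all $x\in d\Gamma$. If $f$ takes values in $\{-1,1\}$, then $F$ can be taken to do so as well.
\end{theorem}

\begin{proof}
Let $Z=\{-1,1\}$ if $f$ takes values in $\{-1,1\}$, and let $Z=[-1,1]$ otherwise. It suffices to find a symmetric, positive semidefinite kernel $G:\Gamma\times\Gamma\to Z$, equal to $1$ on the diagonal, such that
\begin{equation}\label{eq:kernel}
\sum_{j,j'=0}^{K-1}G\big(x+jQ(y),\,x+j'Q(y)\big)\leq4C^2+\eps
\end{equation}
for all $\eps>0$ and all $(K,d,y,x)$ as in the statement. Indeed, such a kernel is the Gram matrix of a family of unit vectors, and these agree up to sign if $Z=\{-1,1\}$.

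Each of these requirements is closed in the compact space $Z^{\Gamma\times\Gamma}$. So it suffices to fix $\eps>0$, finitely many quadruples $(K_i,d_i,y_i,x_i)$, and a finite set $X\subseteq\Gamma$ containing the points $x_i+jQ(y_i)$, $0\leq j<K_i$, and to construct a suitable kernel on $X\times X$. We may assume that there is at least one quadruple.

Put $V_i=Q(y_i)/d_i$ and $V=\prod_iV_i$. These are positive elements of $\Gamma$ whose images in $\Zh$ are units. Enlarge $X$ to contain $V$ and all of the elements $V_i$, $y_i$, and $x_i/d_i$, and apply Lemma~\ref{lem:specialize}. Then apply Theorem~\ref{thm:vector} to $\PP=\{x^*\mid x\in X\}$ and $V^*$, with $m=\prod_id_i$ and $\delta=\eps/\max_iK_i^2$. Call the resulting parameter $w$. By taking $y_0$ large, we ensure that the integers $y_i^*(w)$ and $Q(y_i^*(w))$ are all positive. For $P\in\PP$, define
\[
G_P(x,x')=\big\langle f(n_P+x^*(w)),\,f(n_P+x'^*(w))\big\rangle,\qquad x,x'\in X.
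\]
These are $Z$-valued Gram matrices of unit vectors, and any two of them differ by at most $\delta$ in each entry.

Fix $i$, and let $P=x_i^*$. The positive integer $n_P+x_i^*(w)$ is divisible by $V_i^*(w)$. It is also divisible by $d_i$, since both summands are. These two divisors are coprime, so it is divisible by their product $Q(y_i^*(w))$. Hence
\[
\sum_{j=0}^{K_i-1}f\big(n_P+x_i^*(w)+jQ(y_i^*(w))\big)
\]
is the difference of two sums along homogeneous progressions (one possibly empty) with step in $Q(\N)\cap\N$, and it has norm at most $2C$. Thus $G_P$ satisfies the $i$-th instance of \eqref{eq:kernel} without the term $\eps$. By the choice of $\delta$, any one of the matrices $G_P$ satisfies all of the instances of \eqref{eq:kernel}.
\end{proof}

\subsection{Rationality of the spectrum}

For each prime $p$, let
\[
E_p=\{v_p(Q(\tau))\mid\tau\in\Z_p,\ Q(\tau)\neq0\}.
\]
Call $d\in\N$ a \emph{level} if $v_p(d)\in E_p$ for all $p$. In this case, some indeterminate $u_\tau$ has level $d$. Since $0\in E_p$ for all large $p$, the number $d_0=\prod_pp^{\min E_p}$ is a level, and it divides every level. If $Q$ has a root in $\Z_p$, then $E_p$ is infinite.

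Fix $F$ as in Theorem~\ref{thm:model} and a translation-invariant mean $\lambda$ on the abelian group $(\Gamma,+)$. Consider the bounded functions from $\Gamma$ to the complexification of the target space of $F$, with the seminorm $\|g\|^2=\lambda(x\mapsto\|g(x)\|^2)$. Let $\HH$ be the Hilbert space obtained by dividing out the null functions and completing. The translations $U_xg=g(\,\cdot+x)$ form a unitary representation of $\Gamma$ on $\HH$. Since $\lambda(d\Gamma)=1/d$, the function
\[
F_d=\sqrt d\ \one_{d\Gamma}F
\]
is a unit vector of $\HH$. If $y$ has level $d$, then $Q(y)\in d\Gamma$, and \eqref{eq:model} gives
\begin{equation}\label{eq:meansquare}
\Big\|\sum_{j=0}^{K-1}U_{jQ(y)}F_d\Big\|\leq2C\qquad\text{for all }K\in\N.
\end{equation}

\begin{lemma}\label{lem:periodic}
For every $\eps>0$, there is $N\in\N$ such that for every level $d$ and every $x\in\Gamma$,
\[
\|U_{Nd^{2D}x}F_d-F_d\|\leq\eps.
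\]
\end{lemma}

\begin{proof}
It suffices to prove the bound $\eps/2$ for positive $x$. Choose $K$ and then $L$ so that $32C^2/K\leq\eps^2/4$ and $(D/L)^{2^{-D}}\leq1/(2K)$. Put
\[
W=(DL^D)!\qquad\text{and}\qquad N=a\,D!\,K!\,(W\cdot L!)^D.
\]
Fix a level $d$ and a positive $x\in\Gamma$. For $m\in\N$ and $l\in[L]^D$, let
\[
z_{m,l}=Wd^2(l_1mx+l_2+\dots+l_D).
\]

We claim that for each $m$ there is $\tau\in\Zh$ such that all of the positive elements $y_{m,l}=u_\tau+z_{m,l}$, $l\in[L]^D$, have level $d$. We choose the components $\tau_p$ separately. If $p\mid Wd$, then $p^{v_p(d)+1}$ divides $Wd^2$, so any $\tau_p$ with $v_p(Q(\tau_p))=v_p(d)$ will do. If $p\nmid Wd$, then $p>DL^D$, and $Q$ is non-zero modulo $p$ because $0\in E_p$. At most $DL^D$ residues $\tau_p$ make some $Q(\hat y_{m,l})$ divisible by $p$, and we choose a different one. This proves the claim.

Let $\sigma$ be the spectral measure of $F_d$, a probability measure on the compact group of characters $\psi$ of the discrete group $\Gamma$. By \eqref{eq:meansquare}, for every $J\in\N$,
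\begin{equation}\label{eq:spectral}
\int\E_{m\in[J]}\,\E_{l\in[L]^D}\Big|\sum_{j=0}^{K-1}\psi\big(Q(y_{m,l})\big)^j\Big|^2\,d\sigma(\psi)\leq4C^2.
\end{equation}
Let $\Psi=\{\psi\mid\psi(Nd^{2D}x)\neq1\}$. Fix $\psi\in\Psi$, put $\zeta=\psi(d^{2D}x)$, and let $0<|h|<K$. The $D$-fold difference of $Q(y_{m,l})$, taken between $l_i$ and $l_i'$ in the $i$-th variable, is
\[
a\,D!\,W^Dd^{2D}mx\prod_{i=1}^D(l_i-l_i').
\]
Applying the Cauchy--Schwarz inequality once in each variable therefore gives
\[
\Big|\E_l\,\psi\big(Q(y_{m,l})\big)^h\Big|^{2^D}\leq\E_{l,l'}\,\zeta^{\,m\,n(l,l')},\qquad\text{where }n(l,l')=h\,a\,D!\,W^D\prod_{i=1}^D(l_i-l_i').
\]
The proportion of pairs $(l,l')$ with $n(l,l')=0$ is at most $D/L$. For every other pair, $n(l,l')$ divides $N$. Then $\zeta^{n(l,l')}\neq1$, and the average of $\zeta^{m\,n(l,l')}$ over $m\in[J]$ tends to $0$. By H\"older's inequality,
\[
\limsup_{J\to\infty}\ \E_{m\in[J]}\Big|\E_l\,\psi\big(Q(y_{m,l})\big)^h\Big|\leq(D/L)^{2^{-D}}\leq\frac1{2K}.
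\]
Expanding the square, we see that on $\Psi$ the integrand in \eqref{eq:spectral} has limit inferior at least $K-K^2/(2K)=K/2$. By Fatou's lemma, $\sigma(\Psi)\leq8C^2/K$. It follows that
\[
\|U_{Nd^{2D}x}F_d-F_d\|^2\leq4\sigma(\Psi)\leq\eps^2/4.\qedhere
\]
\end{proof}

Let $\HH_0$ be the set of $g\in\HH$ with $\inf_{n\in\N}\sup_{x\in n\Gamma}\|U_xg-g\|=0$. This is a closed, invariant subspace. By Lemma~\ref{lem:periodic}, it contains $F_d$ for every level $d$. If $\hat x=0$, then $x\in n\Gamma$ for all $n$, so $U_x$ is the identity on $\HH_0$. The representation on $\HH_0$ thus descends to a strongly continuous representation of the compact group $\Zh$, which we also denote by $U$.

The dual group of $\Zh$ is $\Q/\Z$. For each level $d$, there is therefore a probability measure $\mu_d$ on $\Q/\Z$ such that
\[
\langle U_{d\xi}F_d,F_d\rangle=\sum_{\theta\in\Q/\Z}\mu_d(\theta)\,e(\theta\xi),\qquad\xi\in\Zh.
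\]
We record two properties of these measures. First, suppose that $\gamma\in\Zh^\times$ and $d\gamma=Q(\tau)$ for some $\tau\in\Zh$. Applying \eqref{eq:meansquare} with $y=u_\tau$ gives
\begin{equation}\label{eq:dirichlet}
\sum_\theta\mu_d(\theta)\Big|\sum_{j=0}^{K-1}e(j\theta\gamma)\Big|^2\leq4C^2\qquad\text{for all }K\in\N.
\end{equation}
In particular, $\mu_d(0)=0$ for every level $d$.

Second, the average of $\|U_{d\xi}F_d-F_d\|^2$ over $\xi\in n\Zh$ equals $2\mu_d\{\theta\mid n\theta\neq0\}$. So Lemma~\ref{lem:periodic} shows that for every $\eps>0$, there is $N\in\N$ such that
\begin{equation}\label{eq:tight}
\mu_d\{\theta\mid Nd^{2D-1}\theta\neq0\}\leq\eps\qquad\text{for every level }d.
\end{equation}

\subsection{Removing primes from the spectrum}\label{sec:remove}

For $\theta\in\Q/\Z$, let $k_p(\theta)$ be the exponent of $p$ in the order of $\theta$. The next lemma says that the powers of $p$ make separate contributions to the discrepancy. This is the mechanism behind the logarithmic growth in the example of Borwein, Choi, and Coons \cite{BCC}. For multiplicative functions, it was used by Polymath5 and in \cite[Sec.~4]{TaoEDP}.

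\begin{lemma}\label{lem:energy}
For every prime $p$, there is $B_p<\infty$ such that for every level $d$ with $v_p(d)=v_p(d_0)$,
\[
\sum_{\substack{j\geq0\\ dp^j\text{ a level}}}\mu_{dp^j}\{k_p>0\}\leq B_p.
\]
\end{lemma}

\begin{proof}
Regard $\Z_p$ as a direct factor of $\Zh$, and write $\|\beta\|_{\mathbb T}$ for the distance from $\beta$ to the nearest integer. For $\beta\notin\Z$, the Ces\`aro means in $K$ of $|\sum_{j<K}e(j\beta)|^2$ converge to $1/(2\sin^2\pi\beta)$. So \eqref{eq:dirichlet} and Fatou's lemma give
\begin{equation}\label{eq:inverse}
\sum_{\theta\neq0}\mu_d(\theta)\,\|\theta\gamma\|_{\mathbb T}^{-2}\leq8\pi^2C^2
\end{equation}
whenever $\gamma\in\Zh^\times$ and $d\gamma\in Q(\Zh)$.

The set of $\tau\in\Z_p$ with $v_p(Q(\tau))=v_p(d_0)$ is non-empty and open, so it contains a point $\tau_0$ with $Q'(\tau_0)\neq0$. By Hensel's lemma, there is $c\in\N$, depending only on $Q$ and $p$, such that
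\[
Q(\Z_p)\supseteq Q(\tau_0)+p^{v_p(d_0)+c}\Z_p.
\]
Choose $\tau\in\Zh$ with $p$-component $\tau_0$ such that $Q(\tau)=d\gamma_0$ for a unit $\gamma_0$. Then \eqref{eq:inverse} holds for all $\gamma\in\gamma_0+p^c\Z_p$.

Choose $\gamma$ uniformly from this set. Then $\theta\gamma$ is uniformly distributed on a coset of the subgroup of $\Q/\Z$ of order $n=p^{\max(k_p(\theta)-c,0)}$. One of the $n$ points of this coset is within $1/n$ of zero, so the mean of $\|\theta\gamma\|_{\mathbb T}^{-2}$ is at least $n\geq p^{k_p(\theta)-c}$. Averaging \eqref{eq:inverse} gives
\begin{equation}\label{eq:energy}
\sum_{j\geq0}p^j\mu_d\{k_p>j\}\leq\sum_\theta\mu_d(\theta)\,p^{k_p(\theta)}\leq8\pi^2C^2p^c=:B_p.
\end{equation}

Now suppose that $dp^j$ is a level. For $x\in dp^j\Gamma$, we have the pointwise identity
\[
U_xF_{dp^j}-F_{dp^j}=p^{j/2}\,\one_{dp^j\Gamma}\,(U_xF_d-F_d).
\]
Hence, for every $\xi\in\Z_p$,
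\[
\|U_{dp^j\xi}F_{dp^j}-F_{dp^j}\|^2\leq p^j\,\|U_{dp^j\xi}F_d-F_d\|^2.
\]
Integrating over $\xi\in\Z_p$ gives $2\mu_{dp^j}\{k_p>0\}\leq2p^j\mu_d\{k_p>j\}$. The lemma now follows from \eqref{eq:energy}.
\end{proof}

\begin{corollary}\label{cor:remove}
Let $\Pi$ be a finite set of primes such that $Q$ has a root in $\Z_p$ for each $p\in\Pi$, and let $\eps>0$. There is a level $d$ such that all prime factors of $d/d_0$ belong to $\Pi$ and
\[
\sum_{p\in\Pi}\mu_d\{k_p>0\}\leq\eps.
\]
\end{corollary}

\begin{proof}
For $p\in\Pi$, choose the exponents $v_p(d)$ independently and uniformly from the $J$ smallest elements of the infinite set $E_p$. For $p\notin\Pi$, put $v_p(d)=v_p(d_0)$. Fix $p\in\Pi$ and condition on the other exponents. Lemma~\ref{lem:energy} shows that $\mu_d\{k_p>0\}$ has expectation at most $B_p/J$. It remains to take $J\geq\eps^{-1}\sum_{p\in\Pi}B_p$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

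We begin with the necessity of the two conditions. Suppose that $Q$ has no root modulo $M$. For $d\not\equiv0\pmod M$, the sum of $e(jd/M)$ over any $M$ consecutive values of $j$ vanishes. So $f(n)=e(n/M)$ has $\disc_Q(f)\leq M$. If $M$ is a power of $2$, take instead $f(n)=(-1)^{\lfloor2n/M\rfloor}$. Every non-trivial subgroup of $\Z/M\Z$ contains $M/2$, and $f(n+M/2)=-f(n)$. So $f$ sums to zero on each such subgroup, and again $\disc_Q(f)\leq M$.

For sufficiency, we suppose that $\disc_Q(f)\leq C$ and derive a contradiction. By compactness, $Q$ has a root modulo every power of $p$ if and only if it has a root in $\Z_p$.

\begin{proof}[Proof of sufficiency in (I)]
Let $N$ be given by \eqref{eq:tight} with $\eps=1/3$, and let $\Pi$ be the set of primes dividing $Nd_0$. Let $d$ be given by Corollary~\ref{cor:remove} with $\eps=1/3$. On a set of $\mu_d$-measure at least $1/3$, the order of $\theta$ divides $Nd^{2D-1}$ and is divisible by no prime in $\Pi$. All prime factors of $Nd^{2D-1}$ lie in $\Pi$, so this forces $\theta=0$. But $\mu_d(0)=0$.
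\end{proof}

For (II), we use the classical observation that an integer-valued function with bounded ergodic sums gives rise to an eigenfunction; compare \cite{Hal}.

\begin{proof}[Proof of sufficiency in (II)]
Here $F$ takes values in $\{-1,1\}$. By Corollary~\ref{cor:remove} with $\Pi=\{2\}$, there are levels $d_1,d_2,\dots$ such that each $d_i/d_0$ is a power of $2$ and $\mu_{d_i}\{k_2>0\}\to0$. Choose $y_i\in\Gamma$ of level $d_i$.

Let $\Omega$ be the compact set of sequences $\omega\in\{-1,1\}^\Z$ whose sums over all intervals have absolute value at most $2C$, and let $S$ be the left shift on $\Omega$. By \eqref{eq:model}, the map
\[
x\mapsto\big(F(x+jQ(y_i))\big)_{j\in\Z}
\]
sends $d_i\Gamma$ into $\Omega$. The image of the invariant mean $d_i\lambda|_{d_i\Gamma}$ under this map defines, by the Riesz representation theorem, an $S$-invariant probability measure $\nu_i$ on $\Omega$. Passing to a subsequence, assume that $\nu_i$ converges weakly to $\nu$.

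Let $\eps>0$, let $N$ be given by \eqref{eq:tight}, and let $n$ be the odd part of $Nd_0^{2D-1}$. If $Nd_i^{2D-1}\theta=0$ and $k_2(\theta)=0$, then $n\theta=0$. Therefore
\[
\nu_i\{\omega_n\neq\omega_0\}=\tfrac14\|U_{nQ(y_i)}F_{d_i}-F_{d_i}\|^2\leq\mu_{d_i}\{\theta\mid n\theta\neq0\}\leq\eps+\mu_{d_i}\{k_2>0\},
\]
and so $\nu\{\omega_n\neq\omega_0\}\leq\eps$. Hence there are odd numbers $n_1,n_2,\dots$ with $\nu\{\omega_{n_k}\neq\omega_0\}\to0$. By invariance, $g\circ S^{n_k}\to g$ in $L^2(\nu)$ for every function $g$ of finitely many coordinates. By density, the same holds for all $g\in L^2(\nu)$.

On the other hand, $h(\omega)=\limsup_{n\to\infty}(\omega_0+\dots+\omega_n)$ is a Borel, integer-valued function on $\Omega$ with $h(\omega)=\omega_0+h(S\omega)$. So $g=(-1)^h$ satisfies $g\circ S=-g$. Then $g\circ S^{n_k}=-g$ for all $k$, a contradiction.
\end{proof}

\section{Perfect power ratios in syndetic sets}\label{sec:syndetic}

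In this section, we combine Theorem~\ref{thm:C} with the multidimensional polynomial van der Waerden theorem of Bergelson and Leibman. We use it in the following finitary form, which follows from the usual one by compactness.

\begin{theorem}[\cite{BL}]\label{thm:BL}
Let $\phi_1,\dots,\phi_k:\Z\to\Z^n$ be maps whose coordinates are integer polynomials with zero constant term, and let $r\in\N$. There are a finite set $B\subseteq\Z^n$ and $c_0\in\N$ such that for every $r$-coloring of $B$, there are $b\in B$ and $c\in[c_0]$ for which $b,b+\phi_1(c),\dots,b+\phi_k(c)$ lie in $B$ and have the same color.
\end{theorem}

\subsection{Van der Waerden's theorem with a divisibility condition}

\begin{theorem}\label{thm:vdw}
Let $P_1,\dots,P_k,Q\in\Z[u]$ satisfy $P_i(0)=0$ and $Q(0)=1$. Let $G\subseteq\Z$ be syndetic, and let $\chi$ be a finite coloring of $\Z$. There is a finite set $Y\subseteq\N$ such that
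\[
\big\{x\in G\ \big|\ \exists y\in Y,\ Q(y)\text{ divides }x\text{ and }\chi(x+P_i(y))=\chi(x)\text{ for all }i\big\}
\]
is syndetic.
\end{theorem}

\begin{proof}
Refine $\chi$ so that $G$ is a union of color classes, and let $r$ be the number of colors. Suppose that $G$ meets every interval of length $K$. Let $D\geq1$ bound the degrees of the $P_i$, and identify the integer polynomials of degree at most $D$ with $\Z^{D+1}$. Apply Theorem~\ref{thm:BL} to the maps $\phi_i(c)=P_i(cu)$, with $r^K$ colors, to obtain $B$ and $c_0$. Then apply Theorem~\ref{thm:C} to
\[
\PP=B+\{0,\dots,K-1\}\qquad\text{and}\qquad V(u)=\prod_{c=1}^{c_0}Q(cu).
\]
This is allowed because $V(0)=1$. Call the resulting objects $L$ and $Y'$, and put $Y=\{cy\mid c\in[c_0],\ y\in Y'\}$.

Let $I$ be an interval of length $L$. Let $y\in Y'$ and $(n_P)$ be given by Theorem~\ref{thm:C}, and let $\omega:\PP\to[r]$ be the common pattern. Color $b\in B$ by $(\omega(b+j))_{0\leq j<K}$, and let $b$ and $c$ be given by Theorem~\ref{thm:BL}. The colors $\omega(b+j)$ are those of $K$ consecutive integers. So for some $P=b+j$, the color $\omega(P)$ is one of the colors of $G$.

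Put $x=n_P+P(y)$. Then $x\in G$, and $x$ is divisible by $V(y)$ and hence by $Q(cy)$. Moreover,
\[
\chi(x+P_i(cy))=\omega\big(P+P_i(cu)\big)=\omega(P)=\chi(x)
\]
for all $i$. The distance from $x$ to $I$ is bounded independently of $I$, so the set in the statement is syndetic.
\end{proof}

\subsection{Chains and cubes: proof of Theorem \ref{thm:B}}

Fix $k\in\N$, and let $\mathcal S_N=\{a^k\mid a\in\N_{N,1}\}$. A \emph{chain} in $\mathcal S_N$ is a sequence $d_1\mid d_2\mid\dots\mid d_s$ of distinct elements of $\mathcal S_N$. For $j<j'$, the ratio $d_{j'}/d_j$ belongs to $\mathcal S_N\setminus\{1\}$.

\begin{lemma}\label{lem:chain}
Let $A\subseteq\Z$ be syndetic, and let $N,\ell\in\N$. There is $M\in\N$ such that the set of $z\in\Z$ that lie in $d_1A\cap\dots\cap d_\ell A$ for some chain $d_1,\dots,d_\ell$ in $\mathcal S_N\cap[M]$ is syndetic.
\end{lemma}

\begin{proof}
Suppose that $A$ meets every interval of length $K$. Say that a chain $d_1,\dots,d_s$ is \emph{good for $x$} if $d_s$ divides $x$ and the progression $\{x+id_s\mid0\leq i<K\}$ meets each of $d_1A,\dots,d_sA$. We claim that for each $s$, there is $M_s$ such that the set $G_s$ of integers with a good chain of length $s$ in $\mathcal S_N\cap[M_s]$ is syndetic. For $s=1$, take $d_1=M_1=1$.

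Assume the claim for $s$. Color $x\in\Z$ by the set of pairs $(d,i)$ with $d\in[M_s]$, $0\leq i<KM_s$, and $x+i\in dA$. Apply Theorem~\ref{thm:vdw} to this coloring, the set $G_s$, and the polynomials
\[
Q(u)=(1+N\,M_s!\,u)^k\qquad\text{and}\qquad P_i(u)=i\,(Q(u)-1),\quad0\leq i<KM_s.
\]
We obtain a syndetic set of $x\in G_s$, each with a bounded $y\in\N$ such that $Q(y)\mid x$ and
\begin{equation}\label{eq:transplant}
x+i\in dA\quad\Longrightarrow\quad x+iQ(y)=(x+P_i(y))+i\in dA
\end{equation}
for all $d\in[M_s]$ and $0\leq i<KM_s$.

Let $d_1,\dots,d_s\leq M_s$ be good for such an $x$, and put $d_{s+1}=d_sQ(y)$. Since $Q(y)$ is coprime to $d_s$, the number $d_{s+1}$ divides $x$. The progression $\{x+id_{s+1}\mid0\leq i<K\}$ meets $d_1A,\dots,d_sA$ by \eqref{eq:transplant}. It meets $d_{s+1}A$ because $A$ meets every interval of length $K$. This proves the claim for $s+1$.

Take $s=K\ell$ and $x\in G_s$. One of the $K$ points $x+id_s$ belongs to at least $\ell$ of the sets $d_jA$. This point is within $KM_s$ of $x$, so such points form a syndetic set.
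\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Adjoin the non-positive integers to $A$, in a new color, so that $A$ is syndetic in $\Z$. An \emph{$\ell$-witness} for $z\in\Z$ consists of a color class $A'\subseteq A$, a number $d\in\N$, and pairwise coprime $q_1,\dots,q_\ell\in\mathcal S_N\setminus\{1\}$ such that
\[
z\in\Big(d\prod_{i\in I}q_i\Big)A'\qquad\text{for all }I\subseteq[\ell].
\]
We show by induction on $\ell\geq0$ that there is $M$ for which the set $A_\ell$ of integers that have an $\ell$-witness with $d,q_1,\dots,q_\ell\leq M$ is syndetic. For $\ell=0$, take $M=1$ and $A_0=A$.

Given $A_\ell$ and $M$, assign to each element of $A_\ell$ one such witness, and let $r$ be the number of possible witnesses. Apply Lemma~\ref{lem:chain} to $A_\ell$, with modulus $N\cdot M!$ and chains of length $r+1$. For each $z$ in the resulting syndetic set, there are $j<j'$ such that $z/d_j$ and $z/d_{j'}$ are assigned the same witness $(A',d,q_1,\dots,q_\ell)$. The ratio $d_{j'}/d_j$ belongs to $\mathcal S_{N\cdot M!}\setminus\{1\}$, so it is coprime to each $q_i$. Therefore
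\[
(A',\ dd_j,\ q_1,\dots,q_\ell,\ d_{j'}/d_j)
\]
is an $(\ell+1)$-witness for $z$, with entries bounded independently of $z$. This completes the induction.

Finally, choose a positive $z\in A_\ell$ and a witness for it. Put $n=z/(dq_1\cdots q_\ell)$ and write $q_i=a_i^k$. The numbers $n\prod_{i\in I}a_i^k$ are positive and all belong to $A'$.
\end{proof}

\section{Open questions}\label{sec:open}

Theorem~\ref{thm:A} shows that for polynomial steps, the only obstructions to infinite discrepancy are periodic sequences. The shifted primes are a natural next case. Our proof needs many steps that lie in a prescribed polynomial configuration, so it does not apply to them as it stands.

\begin{question}
For which sets of steps does every sequence of unit vectors have infinite discrepancy? Is $\{Q(p)\mid p\text{ prime}\}$ such a set whenever $Q$ has a root in $\Zh^\times$?
\end{question}

We have used compactness freely and have not obtained a rate of growth. For unrestricted steps, an example in \cite[Sec.~1]{TaoEDP} shows that the discrepancy of a sequence of unit vectors, along progressions with at most $n$ terms, can be as small as a constant times $\sqrt{\log n}$.

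\begin{question}
How slowly can the discrepancy of a sequence of signs grow when the steps are restricted to the squares?
\end{question}

The question of \cite{BBHS} remains open, even for three terms. Theorem~\ref{thm:B} provides the two ends $n$ and $na^2$ of a geometric progression, but our argument gives no control over the middle term $na$. In the opposite direction, He \cite{He} and McNew \cite{McN} have constructed sets without geometric progressions whose gaps grow more slowly than any power.

\begin{question}
Does every syndetic subset of $\N$ contain $\{n,na,na^2\}$ for some $n\in\N$ and some integer $a\geq2$?
\end{question}

\begin{thebibliography}{BBHS}
\small

\bibitem[BBHS]{BBHS} M.~Beiglb\"ock, V.~Bergelson, N.~Hindman, and D.~Strauss. Multiplicative structures in additively large sets. \emph{J. Combin. Theory Ser. A}, 113:1219--1242, 2006.

\bibitem[Ber]{Ber} V.~Bergelson. Weakly mixing PET. \emph{Ergodic Theory Dynam. Systems}, 7:337--349, 1987.

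\bibitem[BL]{BL} V.~Bergelson and A.~Leibman. Polynomial extensions of van der Waerden's and Szemer\'edi's theorems. \emph{J. Amer. Math. Soc.}, 9:725--753, 1996.

\bibitem[BCC]{BCC} P.~Borwein, S.~K.~K.~Choi, and M.~Coons. Completely multiplicative functions taking values in $\{-1,1\}$. \emph{Trans. Amer. Math. Soc.}, 362:6279--6291, 2010.

\bibitem[Erd]{Erd} P.~Erd\H{o}s. Some unsolved problems. \emph{Michigan Math. J.}, 4:291--300, 1957.

\bibitem[Fra]{Fra} N.~Frantzikinakis. Good weights for the Erd\H{o}s discrepancy problem. \emph{Discrete Anal.}, 2020:8.

\bibitem[Gla]{Gla} D.~Glasscock. Simultaneous approximation in nilsystems and the multiplicative thickness of return-time sets. arXiv preprint, July 2022.

\bibitem[GKR]{GKR} D.~Glasscock, A.~Koutsogiannis, and F.~K.~Richter. Multiplicative combinatorial properties of return time sets in minimal dynamical systems. \emph{Discrete Contin. Dyn. Syst.}, 39:5891--5921, 2019.

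\bibitem[GW]{GW} M.~X.~Goemans and D.~P.~Williamson. Improved approximation algorithms for maximum cut and satisfiability problems using semidefinite programming. \emph{J. ACM}, 42:1115--1145, 1995.

\bibitem[Gow]{Gow} W.~T.~Gowers. Erd\H{o}s and arithmetic progressions. arXiv:1509.03421.

\bibitem[GR]{GR} B.~Green and I.~Z.~Ruzsa. On the arithmetic Kakeya conjecture of Katz and Tao. \emph{Period. Math. Hungar.}, 78:135--151, 2019.

\bibitem[Hal]{Hal} G.~Hal\'asz. Remarks on the remainder in Birkhoff's ergodic theorem. \emph{Acta Math. Acad. Sci. Hungar.}, 28:389--395, 1976.

\bibitem[He]{He} X.~He. Geometric progression-free sequences with small gaps. arXiv:1501.04121.

\bibitem[HP]{HP} R.~Hochberg and P.~Phillips. Discrepancy one among homogeneous arithmetic progressions. arXiv:1601.02997.

\bibitem[KMF]{KMF} T.~Kamae and M.~Mend\`es France. Van der Corput's difference theorem. \emph{Israel J. Math.}, 31:335--342, 1978.

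\bibitem[KMT]{KMT} O.~Klurman, A.~P.~Mangerel, and J.~Ter\"av\"ainen. Beyond the Erd\H{o}s discrepancy problem in function fields. arXiv:2202.10370.

\bibitem[MM]{MM} A.~Macintyre and D.~Marker. Primes and their residue rings in models of open induction. \emph{Ann. Pure Appl. Logic}, 43:57--77, 1989.

\bibitem[MR]{MR} K.~Matom\"aki and M.~Radziwi\l\l. Multiplicative functions in short intervals. \emph{Ann. of Math. (2)}, 183:1015--1056, 2016.

\bibitem[McN]{McN} N.~McNew. Primitive and geometric-progression-free sets without large gaps. \emph{Acta Arith.}, 192:95--104, 2020.

\bibitem[Pat]{Pat} B.~R.~Patil. Geometric progressions in syndetic sets. \emph{Arch. Math. (Basel)}, 113:157--168, 2019.

\bibitem[Rot]{Roth} K.~F.~Roth. Remark concerning integer sequences. \emph{Acta Arith.}, 9:257--260, 1964.

\bibitem[Ruz]{Ruz} I.~Z.~Ruzsa. Few multiples of many primes. \emph{Studia Sci. Math. Hungar.}, 30:123--125, 1995.

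\bibitem[Tao1]{TaoEDP} T.~Tao. The Erd\H{o}s discrepancy problem. \emph{Discrete Anal.}, 2016:1.

\bibitem[Tao2]{TaoEll} T.~Tao. The logarithmically averaged Chowla and Elliott conjectures for two-point correlations. \emph{Forum Math. Pi}, 4:e8, 2016.

\end{thebibliography}

\end{document}
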